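# The Harnack inequality for super-Brownian motion holds if and only if $d\le 15$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Harnack inequality for all nonnegative $X$-harmonic functions of super-Brownian motion in dimensions $d\le15$, and show that it fails in every domain when $d\ge16$. The same threshold decides the finiteness conjecture of Salisbury and Sezer, the comparison of moment densities with a constant independent of their order, and the Liouville property. For $d\le15$ we also prove the uniform integrability sought in Dynkin's Martin boundary program, and show that every extreme $X$-harmonic function is a deterministic, locally uniform limit of exit densities. The threshold comes from the regularity theory of stable solutions of $-\Delta u=u^2$.

## 1. Introduction

Let $(X_O,P_\mu)$ be the exit measures of super-Brownian motion in $\mathbb R^d$, $d\ge2$, with branching mechanism $2u^2$ [D1]. We use $P_\mu$ also for expectation, and $|\mu|$ for total mass. If $O$ is a bounded smooth domain and $f\ge0$ is continuous on $\partial O$, then
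$$P_\mu e^{-\langle X_O,f\rangle}=e^{-\langle\mu,u\rangle},\qquad \Delta u=4u^2\text{ in }O,\quad u\ge 0,\quad u|_{\partial O}=f.\tag{1}$$

Let $D$ be a domain, and let $\mathcal M_c(D)$ be the set of finite measures with compact support in $D$. A Borel function $H:\mathcal M_c(D)\to[0,\infty]$ is *extended $X$-harmonic* if
$$P_\mu H(X_O)=H(\mu)\qquad\text{for all open }O\Subset D\text{ and }\mu\in\mathcal M_c(O).$$
It is *$X$-harmonic* if it is also finite. By the Markov property, it suffices to check the identity along an exhaustion of $D$. Dynkin [D1, D3, D4] proposed to build a Martin boundary theory on these functions. The classical theory rests on Harnack's inequality, whose analogue has been missing.

### Previous results

Let $Q^O_\mu$ be the law of $X_O$ under $P_\mu$, and fix $x_0\in O$.

* The laws $Q_\mu^O$, for $0\ne\mu\in\mathcal M_c(O)$, are mutually absolutely continuous [D2, Theorem 5.3.2].
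* The densities $H_O^\nu(\mu)=(dQ^O_\mu/dQ^O_{\delta_{x_0}})(\nu)$ have a jointly measurable version that is extended $X$-harmonic in $\mu$ ([D4], [SS1, Theorem 2]). Their extremality is studied in [S].
* If $H$ is extreme and normalized, and $D_j\uparrow D$, then for each $\mu$ the value $H(\mu)$ is the almost sure limit of $H_{D_j}^{X_{D_j}}(\mu)$ under the $H$-transformed law [D4].
* Let $\rho(x;z_1,\dots,z_n)$ be the moment densities of the exit measure of a bounded smooth domain under the excursion measure. Salisbury and Sezer [SS2] proved $\rho(x;z)\le\lambda^n\rho(y;z)$ for $x,y$ in a compact set. They deduced that $H_O^\nu$ is finite everywhere for almost every $\nu$.

To my knowledge, the last estimate is the best comparison inequality known. Three problems are stated in [SS2, §2]:

1. The conjecture that an extended $X$-harmonic function that is finite at one (nonzero) measure is finite everywhere.
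2. Dynkin's question on uniform integrability of the exit densities.
3. The conjecture that every extreme $H$ equals $\lim_jH^{\nu_j}_{D_j}$ for a deterministic sequence $\nu_j$ that does not depend on $\mu$.

### New results

**Theorem A.** *Let $D\subset\mathbb R^d$ be any domain. Each of the following statements is true if $d\le15$ and false if $d\ge16$.*

**(i) Harnack inequality.** *For every compact $K\subset D$ there is $C$ such that*
$$H(\mu)\le \frac{e^{C(|\mu|+|\mu'|)}}{|\mu'|}\,H(\mu')$$
*for every extended $X$-harmonic $H$ in $D$ and all $\mu,\mu'$ supported in $K$ with $\mu'\neq0$.*

**(ii) Finiteness.** *An extended $X$-harmonic function in $D$ that is finite at one nonzero measure is finite everywhere.*

**(iii) Moment densities** *(here $D$ is bounded and smooth). For every compact $K\subset D$ there is $C$, independent of $n$, such that $\rho(x;z_1,\dots,z_n)\le C\rho(y;z_1,\dots,z_n)$ for all $x,y\in K$ and distinct $z_i\in\partial D$.*

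**(iv) Liouville property.** *Every $X$-harmonic function in $\mathbb R^d$ has the form $a+b|\mu|$.*

Apply (i) to $\mu\mapsto Q^O_\mu(A)$. It shows that for $d\le15$ each density $\nu\mapsto H^\nu_O(\mu)$, $\mu\neq0$, is essentially bounded above and away from zero.

For the second theorem, fix $x_0\in D$ and bounded smooth domains $D_1\Subset D_2\Subset\cdots$ that contain $x_0$ and exhaust $D$. Let $\mathcal H(D)$ be the convex set of $X$-harmonic functions with $H(\delta_{x_0})=1$. Let $\mathcal M(K,b)$ be the set of measures on a compact set $K$ with mass at most $b$. Convergence is *locally uniform* if it is uniform on each $\mathcal M(K,b)$ with $K\subset D$.

**Theorem B.** *Let $d\le15$, and let $H_j\in\mathcal H(D_j)$ be arbitrary.*

**(a)** *For every smooth domain $O\Subset D$ containing $x_0$ and every $\mu\in\mathcal M_c(O)$, the variables $H_j(X_O)$, $j$ large, are uniformly integrable under $P_\mu$.*

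**(b)** *A subsequence of $(H_j)$ converges locally uniformly to an element of $\mathcal H(D)$. In particular, $\mathcal H(D)$ is compact.*

**(c)** *For every extreme point $H$ of $\mathcal H(D)$ there is a deterministic sequence $\nu_j$ such that $H^{\nu_j}_{D_j}\to H$ locally uniformly. The $\nu_j$ can be chosen outside any prescribed $Q^{D_j}_{\delta_{x_0}}$-null sets.*

This settles the first problem in every dimension, and the other two for $d\le15$. We do not claim regularity of the kernels in $\nu$, which [SS2] also suggests. Nor do we list the extreme points for bounded domains.

### Method

We assemble the moments into a solution of $-\Delta w+Vw=w^2$ with values in an ordered nilpotent algebra. Usual elliptic estimates do not apply there, because squares need not be positive. However, the grading of the algebra gives a positive solution of the linearized equation. This yields an $L^3$ bound (§2). It also lets us compare high powers of averages of $w$ by reduction to *stable real-valued* solutions (§3). A descent on the power gives Harnack's inequality for $w$ (§4), and Poisson sampling transfers it to exit laws (§§5–6). The counterexamples are in §7.

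## 2. Nilpotent systems

Let
$$\mathcal A_n=\mathbb R[t_1,\dots,t_n]/(t_1^2,\dots,t_n^2),$$
with basis $t^S=\prod_{i\in S}t_i$. Inequalities, absolute values and norms of gradients are taken coefficientwise. Multiplication by a nonnegative element preserves inequalities.

The linear map $a\mapsto\dot a$ given by $t^S\mapsto|S|\,t^S$ is a derivation. For $a,b$ with zero constant term,
$$a\le b\iff\dot a\le\dot b.\tag{2}$$

A *system* in a domain $\Omega$ is a $C^2$ function $w:\Omega\to\mathcal A_n$, for some $n$, that is nonnegative, has zero constant term, and satisfies
$$-\Delta w+Vw=w^2 .$$
Here the potential $V\ge0$ is a continuous real function. Applying the derivation gives
$$-\Delta\dot w+V\dot w=2w\dot w.\tag{3}$$

**Theorem C.** *Let $d\le15$, let $K\subset\Omega$ be compact, and let $\kappa\ge0$. There is $C=C(K,\Omega,\kappa)$ such that every system in $\Omega$ with $V\le\kappa$ satisfies*
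$$w(x)+|\nabla w(x)|+w(x)w(x')\le Cw(y)\qquad(x,x',y\in K).$$

Throughout the paper, constants are independent of $n$ and $w$.

We use three standard scalar facts. Write $\mathsf M_rf(x)$ for the mean of $f$ on $\partial B(x,r)$, where $\overline B(x,r)\subset\Omega$. If $f\ge0$ and $\Delta f\le f$, then
$$\mathsf M_rf(x)\le(1+r^2)f(x)\qquad(r\le1).\tag{4}$$
Indeed, $\mathsf M_rf(x)/\mathsf M_r(e^{y_1})(0)$ is nonincreasing in $r$, and the denominator is at most $\cosh r$. Scaling and chaining (4) give the weak Harnack inequality: if $f\geq 0$ and $\Delta f\le\kappa f$, then
$$\int_Kf\le C(K,\Omega,\kappa)\min_Kf.\tag{5}$$
Finally, Green's representation in a ball gives, for every $C^2$ function $f\ge0$,
$$|\nabla f(x)|\le\frac d\delta\,\mathsf M_\delta f(x)+C\int_{B(x,\delta)}|x-y|^{1-d}|\Delta f(y)|\,dy.\tag{6}$$
These facts apply to each coefficient of $w$ and $\dot w$, given the corresponding bound on $V$.

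Write $B_r=B(0,r)$. Fix a radial $\eta\in C_c^\infty(B_1)$ with $\eta\ge0$ and $\int\eta=1$. Set
$$\eta_r=r^{-d}\eta(\cdot/r),\qquad w_r=\eta_r*w,\qquad m_r=w_r(0),\qquad m=m_1 .$$
Let $\Gamma_r$ be the average, over $y\sim\eta$, of the Green function of $B_{r|y|}$ with pole at $0$. It is radial, nonnegative, increasing in $r$, and supported in $B_r$. Moreover,
$$\int\Gamma_r\le Cr^2,\qquad w-w_r=\Gamma_r*(-\Delta w).\tag{7}$$

**Lemma 1** (all dimensions). *Let $w$ be a system in $B_2$ with $V\le1$. Let $0<R<2$ and $0<\delta\le(2-R)/4$. Then, with $C=C(d,R)$:*

**(a)** $\int_{B_R}(w+w^2)\le Cm$ *and* $m^2\le Cm$.

**(b)** $\int_{B_R}w^3\le Cm$.

**(c)** $\int_{B_R}|w^2-w_\delta^2|\le C\delta^2m$ *and* $\int_{B_R}w^2\le C\delta^2m+C\delta^{-d}m^2$.

*Proof.* (a) By (5), $\int_{B_R}w\le Cm$ for every $R<2$. For a cutoff function $\phi$,
$$\int\phi w^2=\int(-\Delta\phi+V\phi)w\le Cm.$$
Also $m\le Cw(x)$ on $B_1$ by (5). Squaring and integrating gives $m^2\le Cm$.

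(b) The equation and (3) give
$$w^2\dot w=\dot w\Delta w-w\Delta\dot w=2\operatorname{div}(\dot w\nabla w)-\Delta(w\dot w).$$
Fix $R'\in(R,2)$, and put $I(s)=\int_{B_s}w^2\dot w$ and $L=\int_{B_{R'}}w\dot w$. Let $R\le s<s+h\le R'$. Test the identity with a cutoff that equals $1$ on $B_s$ and is supported in $B_{s+h/2}$:
$$I(s)\le\frac Ch\int_{B_{s+h/2}}\dot w|\nabla w|+\frac C{h^2}L .$$
Let $r=\varepsilon h$ with $\varepsilon\le1/4$. By (4), (6) and $|\Delta w|\le w^2+w$,
$$|\nabla w(x)|\le\frac Crw(x)+C\int_{B(x,r)}|x-y|^{1-d}w(y)^2\,dy.$$
By (4) again,
$$\int_{B(y,r)}|x-y|^{1-d}\dot w(x)\,dx\le Cr\,\dot w(y).$$
Fubini's theorem now gives
$$I(s)\le C\varepsilon I(s+h)+C\varepsilon^{-1}h^{-2}L.$$
Choose $\varepsilon$ with $C\varepsilon\le1/8$, and iterate from $s=R$ with steps $h_i=2^{-i-1}(R'-R)$, $i\ge0$. Since $I(R')$ is finite, we obtain $I(R)\le CL$. By (a) and (2), $L\le C\dot m$. Thus $\int_{B_R}w^2\dot w\le C\dot m$, and (2) gives (b).

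(c) By (4) and (7), $w_\delta\le2w$ and $|w-w_\delta|\le\Gamma_\delta*(w^2+w)$. Also $\Gamma_\delta*w\le C\delta^2w$ by (4). Hence
$$\int_{B_R}|w^2-w_\delta^2|\le3\int_{B_{R+\delta}}(w^2+w)\,(\Gamma_\delta*w)\le C\delta^2\int_{B_{R+\delta}}(w^3+w^2)\le C\delta^2m.$$
The last claim follows from $w_\delta\le C\delta^{-d}m$ on $B_R$ and $\int_{B_R}w_\delta\le Cm$. ∎

By (2), we also have $\int_{B_R}\dot w\le C\dot m$ and $m\dot m\le C\dot m$.

## 3. Reduction to stable scalar solutions

The next lemma is the only place where $d\le15$ enters. It is a form of the estimate of Crandall–Rabinowitz [CR] and Farina [F]. We include the proof because our solutions are not known in advance to be smooth.

**Lemma 2.** *Let $d\le15$. There is $A_0=A_0(d)\ge1$ with the following property. Let $0\le v\in L^3_{\rm loc}(B_2)$ be real-valued with $\int\eta v=1$. Let $\sigma\ge0$ and $u=\sigma v$. Suppose that $-\Delta v=uv$ in distributions and that*
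$$2\int u\zeta^2\le\int|\nabla\zeta|^2\qquad(\zeta\in C_c^\infty(B_2)).\tag{8}$$
*Then $v\le A_0$ almost everywhere in $B_1$.*

*Proof.* For a cutoff $\phi$, the mollified equation gives
$$\int\phi^2|\nabla v_\delta|^2=\sigma\int\phi^2v_\delta\,(v^2)_\delta+\tfrac12\int v_\delta^2\,\Delta(\phi^2).$$
This is bounded as $\delta\to0$, so $v\in H^1_{\rm loc}$. By density, both $-\Delta u=u^2$ and (8) can be tested with compactly supported functions in $H^1\cap L^3$.

Put $\alpha=10/3$. Then
$$\gamma:=\frac{\alpha^2}{2\alpha-1}=\frac{100}{51}<2,\qquad q:=2\alpha+1=\frac{23}3>\frac d2 .$$
Let $F(s)=s\min(s,N)^{\alpha-1}$ and $G(s)=s\min(s,N)^{2\alpha-2}$. These Lipschitz functions satisfy
$$sG=F^2,\qquad (F')^2\le\gamma G',\qquad G^2\le F^2G'.$$
Test the equation with $G(u)\zeta^2$, and (8) with $F(u)\zeta$. Young's inequality gives
$$(1-\varepsilon)\int G'(u)|\nabla u|^2\zeta^2\le\int uF(u)^2\zeta^2+C_\varepsilon\int F(u)^2|\nabla\zeta|^2,$$
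$$2\int uF(u)^2\zeta^2\le(1+\varepsilon)\gamma\int G'(u)|\nabla u|^2\zeta^2+C_\varepsilon\int F(u)^2|\nabla\zeta|^2 .$$
Since $\gamma<2$, a small $\varepsilon$ yields $\int uF(u)^2\zeta^2\le C\int F(u)^2|\nabla\zeta|^2$.

Take $\zeta=\phi^q$, where $\phi$ is a cutoff equal to $1$ on $B_{3/2}$. Then
$$\int uF(u)^2\phi^{2q}\le C_1\int F(u)^2\phi^{2q-2}.$$
The part of the right side where $u\phi^2\ge2C_1$ is absorbed by the left side. Elsewhere, $F(u)^2\phi^{2q-2}\le(u\phi^2)^{2\alpha}\le(2C_1)^{2\alpha}$. Letting $N\to\infty$ gives $\|u\|_{L^q(B_{3/2})}\le C$.

Since $q>d/2$, the local boundedness theorem for the linear equation $-\Delta v=uv$ [HL, Theorem 4.1] gives $\sup_{B_1}v\le C\int_{B_{3/2}}v$. The last integral is bounded because $v$ is superharmonic and $\int\eta v=1$. ∎

Fix $A=A_0+1$ and $\theta=1/(2A)$. Call a system in $B_2$ *$k$-admissible* if $V\le1/k$.

**Proposition 3.** *Let $d\le15$. There is an integer $k\ge1$ such that every $k$-admissible system satisfies*
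$$\dot m\,m^{k-1}m_\theta\le A\,\dot m\,m^k.\tag{9}$$

The proof uses the principle that extreme states are multiplicative. This principle underlies the Kadison–Dubois–Krivine representation theorem. The version for modules appears in [BSS].

*Proof.* **Step 1: an ordered module.** Let $\mathcal R$ be the real polynomial algebra generated by a symbol $s$ and by symbols $[f]$ that depend linearly on $f\in C_c(B_2)$. Let $\mathcal N=\mathcal R\otimes C_c(B_2)$ and $\mathbf e=1\otimes\eta$. The symbols $s$, $[f]$ and $1\otimes g$ will play the roles of $m$, $\int fw/m$ and $\int g\dot w/\dot m$.

Precisely, write $w(f)=\int fw$, and for $k\ge j$ define
$$E_k^w\big(s^i[f_1]\cdots[f_j]\big)=m^{k+i-j}\,w(f_1)\cdots w(f_j),\qquad E^w_k(P\otimes g)=E_k^w(P)\,\dot w(g).$$
By linearity, $E_k^w\xi$ is defined for each $\xi$ in $\mathcal R$ or $\mathcal N$ once $k$ is large.

Write $\xi\succeq0$ if, for some $k$, we have $E_k^w\xi\ge0$ for all $k$-admissible $w$. Since $E^w_{k+1}=mE^w_k$, this then holds for all larger $k$. Sums of positive elements are therefore positive. So are products, because $E^w_{k+l}(P\xi)=E^w_k(P)E^w_l(\xi)$.

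By Lemma 1(a), the elements $C\pm s$, $C\pm[f]$ and $C\mathbf e\pm1\otimes g$ are positive for large $C$. The identity
$$2(ab\pm xy)=(a+x)(b\pm y)+(a-x)(b\mp y)$$
extends this to products. So for every $P\in\mathcal R$ and $\xi\in\mathcal N$ there is $C$ with
$$C\pm P\succeq0,\qquad C\mathbf e\pm\xi\succeq0.\tag{10}$$

A *state* is a linear map $\Lambda:\mathcal N\to\mathbb R$ that is nonnegative on positive elements and satisfies $\Lambda(\mathbf e)=1$. By (10), the states form a convex set that is compact under pointwise convergence.

**Step 2: an extreme state.** Suppose that the proposition is false. For every $k$ there are then a $k$-admissible system $w^{(k)}$ and a coefficient functional $\ell_k$ with
$$\ell_k(\dot m\,m^{k-1}m_\theta)>A\,\ell_k(\dot m\,m^k).$$
Since $m_\theta\le Cm$, the number $\ell_k(\dot m\,m^k)$ is strictly positive. By (10), the ratios
$$\ell_k\big(E_k^{w^{(k)}}\xi\big)\big/\ell_k\big(E_k^{w^{(k)}}\mathbf e\big)$$
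are eventually bounded for each $\xi\in\mathcal N$. Their limit along a free ultrafilter is a state with $\Lambda([\eta_\theta]\mathbf e)\ge A$. A continuous linear functional attains its maximum over a compact convex set at an extreme point. So we may take $\Lambda$ extreme.

We claim that $\Lambda(P\xi)=\Lambda(P\mathbf e)\Lambda(\xi)$. By (10) and an affine change of $P$, we may assume $\frac13\preceq P\preceq\frac23$. With $p=\Lambda(P\mathbf e)$,
$$\Lambda=p\,\frac{\Lambda(P\,\cdot)}p+(1-p)\,\frac{\Lambda((1-P)\,\cdot)}{1-p}$$
is a convex combination of states. Extremality proves the claim.

By the Riesz representation theorem, there are a number $\sigma\ge0$ and Radon measures $v,\varphi$ on $B_2$ such that
$$\Lambda\big(s^i[f_1]\cdots[f_j]\otimes g\big)=\sigma^i\,v(f_1)\cdots v(f_j)\,\varphi(g).$$
They satisfy $v(\eta)=\varphi(\eta)=1$ and $v(\eta_\theta)\ge A$.

**Step 3: the limit is a stable solution.** Fix $0\le f\in C_c^\infty(B_2)$ and a small $\delta>0$. For systems with $V\le\delta^2$, Lemma 1, (3) and (4) give
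$$\Big|w(-\Delta f)-\int fw_\delta^2\Big|\le C\delta^2m,\qquad\int fw_\delta^3\le Cm,$$
$$2\int fw_\delta\dot w_\delta\le(1+\delta^2)^2\int(-\Delta f+Vf)\,\dot w\le\dot w(-\Delta f)+C\delta^2\dot m,$$
with $C$ independent of $\delta$.

The three nonlinear expressions are integrals of $w\otimes w$, $w\otimes w\otimes w$ and $w\otimes\dot w$ against continuous compactly supported kernels. Approximate these kernels uniformly within $\varepsilon$ by finite sums of product functions supported in a fixed compact set. By Lemma 1(a), the errors are at most $C\varepsilon m$, $C\varepsilon m$ and $C\varepsilon\dot m$. The resulting inequalities say that certain elements of $\mathcal R$ and $\mathcal N$ are positive. Apply $\Lambda$, after multiplying the elements of $\mathcal R$ by $\mathbf e$, and let $\varepsilon\to0$. We get
$$\Big|v(-\Delta f)-\sigma\int fv_\delta^2\Big|\le C\delta^2,\qquad\sigma^2\int fv_\delta^3\le C,\tag{11}$$
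$$2\sigma\int fv_\delta\varphi_\delta\le\varphi(-\Delta f)+C\delta^2.\tag{12}$$

Let $\delta\to0$. If $\sigma=0$, then (11) shows that $v$ is a harmonic function. If $\sigma>0$, it shows that $v\in L^3_{\rm loc}$ and $-\Delta v=\sigma v^2$. In both cases put $u=\sigma v$.

By (12), $\varphi$ is superharmonic. It is nonzero, so it is a locally integrable, strictly positive function. Fatou's lemma in (12) gives $-\Delta\varphi\ge2u\varphi$. Mollify this inequality and test it with $\zeta^2/\varphi_\delta$:
$$2\int\frac{(u\varphi)_\delta}{\varphi_\delta}\zeta^2\le\int\Big(2\zeta\,\nabla\zeta\cdot\frac{\nabla\varphi_\delta}{\varphi_\delta}-\zeta^2\frac{|\nabla\varphi_\delta|^2}{\varphi_\delta^2}\Big)\le\int|\nabla\zeta|^2 .$$
Fatou's lemma gives (8). By Lemma 2, $v(\eta_\theta)\le A_0<A$, a contradiction. ∎

## 4. Proof of Theorem C

Let $k$ be as in Proposition 3, and let $w$ be $k$-admissible. We first prove $w(0)\le Cm$.

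**Step 1: high powers.** Iterating (9) gives $\dot m\,m^{k-1}m_\theta^i\le A^i\dot m\,m^{k-1+i}$. We also have $m_\theta\le C_2m$ and $\dot m_\theta\le C_2\dot m$ for a constant $C_2$. For $J\ge k$, it follows that
$$\dot m_\theta\, m_\theta^{J-1}\le C_2^k\,\dot m\,m^{k-1}m_\theta^{J-k}\le C_2^kA^{J-k}\,\dot m\,m^{J-1}.$$
Fix $J\ge\max(k,2)$ so large that $C_2^kA^{J-k}\le(2A)^J=\theta^{-J}$. By (2),
$$m_\theta^J\le\theta^{-J}m^J.\tag{13}$$

**Step 2: a recursion between scales.** The function $\Gamma_1-\Gamma_\theta$ is nonnegative and supported in $B_1$. It is bounded, since its Laplacian $\eta_1-\eta_\theta$ is smooth. By (7) and Lemma 1(c), for $0<\delta\le1/4$,
$$m_\theta\le m+C\int_{B_1}w^2\le(1+C\delta^2)m+C\delta^{-d}m^2.\tag{14}$$

For $r\le1$, the system $r^2w(r\,\cdot)$ is again $k$-admissible. Put $a_i=m_{\theta^i}$. Apply (13), Lemma 1(a) and (14) at the scales $r=\theta^i$:
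$$a_i^J\le C\theta^{-iJ}m,\qquad\theta^{2i}a_i^2\le Ca_i,\tag{15}$$
$$a_{i+1}\le(1+C\delta^2)a_i+C\delta^{-d}\theta^{2i}a_i^2.\tag{16}$$

**Step 3: descent on the power.** Let $\varepsilon=1/(4d)$. Fix $\delta$ so small that $b:=(1+C\delta^2)^J<\theta^{-\varepsilon}$, with $C$ as in (16). Raise (16) to a power $j<J$, and reduce the higher powers of $a_i$ using the second inequality in (15). This gives
$$a_{i+1}^j\le b\,a_i^j+C\theta^{2i}a_i^{j+1}.$$
We claim that, for $1\le j\le J$,
$$a_i^j\le C\theta^{-i\beta_j}m,\qquad\beta_j=\max(2j-J,\varepsilon).$$
For $j=J$ this is (15). Suppose that it holds for $j+1$. Since $\beta_{j+1}-2\le\beta_j$,
$$a_{i+1}^j\le b\,a_i^j+C\theta^{-i\beta_j}m.$$
As $b<\theta^{-\beta_j}$ and $a_0^j\le Cm$, summing a geometric series proves the claim for $j$. Since $J\ge2$, the case $j=1$ reads $a_i\le C\theta^{-i\varepsilon}m$.

**Step 4: conclusion.** Insert this bound into (16), now with $\delta=\frac14\theta^{i/d}$:
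$$a_{i+1}\le a_i+C\big(\theta^{i(2/d-\varepsilon)}+\theta^{i(1-2\varepsilon)}\big)m.$$
The errors are summable, so $w(0)=\lim_ia_i\le Cm$.

Now let $w$ be as in Theorem C. For a fixed small $r$, the system $r^2w(x+r\,\cdot)$ is $k$-admissible for every $x\in K$. By what we have proved and by (5),
$$w(x)\le Cw_r(x)\le Cw(y).$$
By Lemma 1(a),
$$w(x)w(x')\le Cw(x)^2\le Cw_r(x)^2\le Cw_r(x)\le Cw(y).$$
These bounds on a slightly larger compact set, together with (6), give the gradient bound. ∎

## 5. Proof of Theorem A for $d\le15$

### Moments as systems

Let $O$ be a bounded smooth domain. A *test functional* is a function of finite measures $\nu$ on $\partial O$ of the form
$$\Phi(\nu)=e^{-\beta|\nu|}\prod_{i=1}^n\langle\nu,f_i\rangle,\qquad\beta>0,\quad n\ge0,\quad0\le f_i\in C(\partial O).$$

For small $t\in\mathbb R^n$, let $u_t$ solve (1) with boundary value $\beta-\sum t_if_i$. By the implicit function theorem, $t\mapsto u_t\in C(\overline O)$ is smooth. Taking Taylor series at $0$ modulo $(t_1^2,\dots,t_n^2)$ is an algebra homomorphism into $\mathcal A_n$. Write the image of $u_t$ as $u-w/4$, where $u=u_0$. Then
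$$-\Delta w+8uw=w^2,\qquad w|_{\partial O}=4\sum t_if_i.$$
The maximum principle and induction on the degree give $w\ge0$. So $w$ is a system with $V=8u$.

Differentiating (1) gives the usual moment formula [D2, Chapter 5] in the form
$$Q_\mu^O(\Phi)=\ell\big(Z(\mu)\big),\qquad Z(\mu)=\exp\langle\mu,\tfrac14w-u\rangle,\tag{17}$$
where $\ell$ is the coefficient of $t_1\cdots t_n$. For $n=0$ we have $\mathcal A_0=\mathbb R$ and $w=0$.

The Keller–Osserman bound (see [D1]) states that
$$u(x)\le C_d\operatorname{dist}(x,\partial O)^{-2}.\tag{18}$$
Hence Theorem C applies on compact subsets of $O$, with constants independent of $\Phi$.

The next lemma uses Poisson sampling of the exit measure, an idea employed in [SS1].

**Lemma 4.** *Let $Q,Q'$ be finite measures on the space of finite measures on $\partial O$. If $Q(\Phi)\le Q'(\Phi)$ for all test functionals, then $Q\le Q'$. If this is assumed only for $n\ge1$, then $Q\le Q'$ on $\{\nu\ne0\}$.*

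*Proof.* By partitions of unity, every nonnegative continuous function on $(\partial O)^n$ is a uniform limit of sums of products of nonnegative continuous functions. So the hypothesis gives an inequality of measures,
$$\int e^{-\beta|\nu|}\nu^{\otimes n}\,Q(d\nu)\le\int e^{-\beta|\nu|}\nu^{\otimes n}\,Q'(d\nu).$$
Let $F\ge0$ be bounded and weakly continuous, and set
$$F_\beta(\nu)=e^{-\beta|\nu|}\sum_{n\ge0}\frac{\beta^n}{n!}\int F\Big(\frac1\beta\sum_{i=1}^n\delta_{z_i}\Big)\nu^{\otimes n}(dz).$$
Then $Q(F_\beta)\le Q'(F_\beta)$. The law of large numbers for Poisson random measures shows that $F_\beta\to F$ boundedly as $\beta\to\infty$. Thus $Q(F)\le Q'(F)$, and $Q\le Q'$.

For the second statement, add to $Q'$ a point mass at $\nu=0$ of size $Q(1)$, and apply the first. ∎

### Proof of (i) and (ii)

Choose a smooth domain $O$ with $K\subset O\Subset D$. Theorem C gives $\langle\mu,w\rangle^j\le(C|\mu|)^jw(y)$ for $j\ge1$ and $y\in K$. Together with (18), this yields
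$$Z(\mu)\le1+\tfrac14e^{C|\mu|}w(y),\qquad Z(\mu')\ge e^{-C|\mu'|}\big(1+\tfrac14\langle\mu',w\rangle\big).\tag{19}$$
Average the first inequality over $y\sim\mu'/|\mu'|$, and use $1\le e^{|\mu'|}/|\mu'|$. After enlarging $C$,
$$Z(\mu)\le\frac{e^{C(|\mu|+|\mu'|)}}{|\mu'|}\,Z(\mu').$$
By (17) and Lemma 4, the same inequality holds between $Q^O_\mu$ and $Q^O_{\mu'}$. Integrating $H$ proves (i), and (ii) follows.

### Proof of (iii)

Let $\mathcal G$ be the Dirichlet Green operator of $-\Delta$ in $D$. The densities $\rho_S=\rho(\cdot\,;(z_i)_{i\in S})$ are finite. They are Poisson kernels when $|S|=1$, and for $|S|\ge2$ they satisfy
$$\rho_S=4\sum_{\emptyset\ne T\subsetneq S}\mathcal G(\rho_T\,\rho_{S\setminus T}).$$
See [D2, Theorem 5.3.1] and [SS2]. Other normalizations multiply $\rho_S$ by a factor that depends only on $|S|$, which does not affect (iii).

By induction, each $\rho_S$ is smooth in $D$. Thus $4\sum_{S\ne\emptyset}\rho_St^S$ is a system with $V=0$, and Theorem C gives (iii).

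### Proof of (iv)

Take $O=B_R$. By (18), $R^2w(R\,\cdot)$ is a system in $B_{1/2}$ whose potential is bounded by a dimensional constant. So for $x,x'\in B_{R/4}$,
$$|w(x)-w(0)|\le C\frac{|x|}Rw(0),\qquad w(x)w(x')\le\frac C{R^2}w(0),\qquad u(x)\le\frac C{R^2}.$$
Fix $\mu\ne0$ and let $R\to\infty$. Uniformly over test functionals with $n\ge1$,
$$\ell(Z(\mu))=\tfrac14\big(|\mu|+o(1)\big)\,\ell(w(0)).$$
The same holds with $\delta_0$ in place of $\mu$. By Lemma 4, there are $\varepsilon_R\to0$ such that
$$(|\mu|-\varepsilon_R)\,Q^{B_R}_{\delta_0}\le Q^{B_R}_\mu\le(|\mu|+\varepsilon_R)\,Q^{B_R}_{\delta_0}\qquad\text{on }\{\nu\ne0\}.$$
Letting $\beta\to\infty$ in (1) and using (18) gives $P_\mu(X_{B_R}=0)\ge e^{-C|\mu|/R^2}\to1$. Now integrate an $X$-harmonic function $H$ over $\{\nu\ne0\}$ and let $R\to\infty$:
$$H(\mu)-H(0)=|\mu|\,\big(H(\delta_0)-H(0)\big).$$
This proves (iv). ∎

## 6. Proof of Theorem B

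Let $\|\mu-\mu'\|$ be the bounded Lipschitz distance. It makes each $\mathcal M(K,b)$ a compact metric space.

**Lemma 5.** *Let $d\le15$, and let $O\Subset O'$ be bounded smooth domains containing $x_0$. Let $H$ be $X$-harmonic in a domain containing $\overline{O'}$. Let $K\subset O$ be compact and $\mu,\mu'\in\mathcal M(K,b)$. Then, with $C=C(O,O',K,b,x_0)$,*
$$|H(\mu)-H(\mu')|\le C\|\mu-\mu'\|\,H(\delta_{x_0}),\tag{20}$$
$$P_\mu\big[\,|X_O|\,H(X_O)\big]\le CH(\delta_{x_0}).\tag{21}$$

*Proof.* Construct $u_t,u,w,Z$ from a test functional $\Phi$ for $O'$, and put $Y=1+w(x_0)$. Theorem C and (19) give
$$Z\le CY\ \text{ on }\mathcal M(K,b),\qquad Y^2\le CY\le CZ(\delta_{x_0}).\tag{22}$$

The gradient bounds for $w$ and $u$ give
$$|\langle\mu-\mu',\tfrac14w-u\rangle|\le C\|\mu-\mu'\|\,Y.$$
Differentiating $Z$ along the segment from $\mu'$ to $\mu$, we obtain
$$Z(\mu)\le Z(\mu')+C\|\mu-\mu'\|\,Z(\delta_{x_0}).$$
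Lemma 4 and symmetry in $\mu,\mu'$ prove (20).

For (21), let $u_{t,\tau}$ solve (1) in $O$ with boundary value $u_t+\tau$. By the Markov property,
$$P_\mu\exp\Big(-\tau|X_O|-\big\langle X_{O'},\beta-\textstyle\sum t_if_i\big\rangle\Big)=e^{-\langle\mu,u_{t,\tau}\rangle}.$$
Differentiate at $\tau=0$ and take Taylor coefficients in $t$. This gives
$$P_\mu\big[|X_O|\,\Phi(X_{O'})\big]=\ell\big(\langle\mu,h\rangle Z(\mu)\big),\tag{23}$$
where $h:\overline O\to\mathcal A_n$ solves
$$\mathcal Lh=0,\qquad h|_{\partial O}=1,\qquad\mathcal L=-\Delta+8u-2w.$$

The operator $\mathcal L$ satisfies the comparison principle in $O$. This follows by induction on the degree, since $w\ge0$ has no constant term. In particular, $h\ge0$ and the constant term of $h$ is at most $1$.

Put $p=\dot w(x_0)$. By Theorem C and (2),
$$C^{-1}p\le\dot w\le Cp,\qquad|\nabla\dot w|\le Cp\qquad\text{on }\overline O.$$
Since $\mathcal L(ph)=0=\mathcal L\dot w$, comparison gives $ph\le C\dot w\le Cp$. Therefore
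$$\mathcal L\dot h=2\dot wh\le Cp,\qquad\dot h|_{\partial O}=0.$$
Let $g(x)=N-e^{\lambda x_1}$. Choose $\lambda$ large, and then $N$ so that $g\ge0$ on $\overline O$. For some constant $c>0$,
$$\mathcal L(g\dot w)=e^{\lambda x_1}\big(\lambda^2\dot w+2\lambda\,\partial_1\dot w\big)\ge cp.$$
Comparison gives $\dot h\le Cg\dot w\le Cp$, and so $h\le CY$ by (2).

By (22) and (23),
$$P_\mu\big[|X_O|\,\Phi(X_{O'})\big]\le C\,Q^{O'}_{\delta_{x_0}}(\Phi).$$
Lemma 4, applied to the finite measure $P_\mu[|X_O|;\,X_{O'}\in\cdot\,]$, lets us replace $\Phi$ by $H$. The Markov property then gives (21). ∎

**Proof of (a).** Fix a smooth domain $O'$ with $O\Subset O'\Subset D$. For large $j$, Theorem A(i) in $O'$ gives $\log^+H_j(X_O)\le C(1+|X_O|)$. By (21), the quantities
$$P_\mu\big[H_j(X_O)\log^+H_j(X_O)\big]$$
are bounded. This implies uniform integrability.

**Proof of (b).** By Theorem A(i), (20) and the Arzelà–Ascoli theorem, a subsequence converges locally uniformly to a function $H$ with $H(\delta_{x_0})=1$. By (a), the mean value property in each $D_i$ passes to the limit. So $H\in\mathcal H(D)$.

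**Proof of (c).** For almost every $\nu$ we have $H^\nu_{D_j}(\delta_{x_0})=1$, so $H^\nu_{D_j}\in\mathcal H(D_j)$ by Theorem A(ii). The probability measure $\pi_j(d\nu)=H(\nu)\,Q^{D_j}_{\delta_{x_0}}(d\nu)$ satisfies
$$\int H^\nu_{D_j}(\mu)\,\pi_j(d\nu)=P_\mu H(X_{D_j})=H(\mu)\qquad(\mu\in\mathcal M_c(D_j)).\tag{24}$$

Choose a sequence $(\mu_i)$ in $\mathcal M_c(D)$ that contains a dense subset of each $\mathcal M(\overline{D_l},l)$. For $G$ in $\mathcal H(D_j)$ or $\mathcal H(D)$, set $\iota G=(G(\mu_i))_i$, with undefined entries replaced by $0$. By Theorem A(i), all these points lie in one compact product $\prod_i[0,c_i]$. The map $\iota$ is an affine homeomorphism from $\mathcal H(D)$ onto its image.

Let $\lambda_j$ be the law of $\iota H^\nu_{D_j}$ under $\pi_j$. By (b), every weak limit point of $(\lambda_j)$ is supported on the compact convex set $\iota\mathcal H(D)$. By (24), its barycenter is $\iota H$. An extreme point is the barycenter only of its own point mass, so $\lambda_j\to\delta_{\iota H}$.

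We can therefore choose $\nu_j$, outside any prescribed null sets, with $\iota H_{D_j}^{\nu_j}\to\iota H$. By (b), the convergence is locally uniform. ∎

## 7. Proof of Theorem A for $d\ge16$

Let $O$ be a bounded smooth domain, and let $\mathcal G$ be the Dirichlet Green operator of $-\Delta$ in $O$. For continuous $f\ge0$ on $\partial O$, let $v_1$ be the harmonic extension of $f$, and set
$$v_n=4\sum_{i=1}^{n-1}\mathcal G(v_iv_{n-i})\quad(n\ge2),\qquad W_f=\sum_{n\ge1}v_n.$$
Then $n!\,v_n(x)$ is the integral of $\rho(x;z)\prod_if(z_i)$ against surface measure on $(\partial O)^n$. Summing the moment formulas, in which all terms are nonnegative, gives
$$P_\mu e^{\langle X_O,f\rangle}=e^{\langle\mu,W_f\rangle}\in[1,\infty].\tag{25}$$
The function $W_f$ solves $W_f=v_1+4\mathcal G(W_f^2)$. By induction on the partial sums, it lies below every nonnegative supersolution of this integral equation.

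Put
$$c=\frac{d-4}2,\qquad W(x)=\frac c{|x|^2},\qquad W(0)=\infty.$$
Then $-\Delta W=4W^2$ in distributions on $\mathbb R^d$. The analytic facts about this singular solution used below go back to [JL]; see also [BV].

**Lemma 6.** *Let $d\ge16$. Let $U$ be either $W$, or a smooth radial solution of $-\Delta U=4U^2$ in $\mathbb R^d$ with $0\le U\le W$. Then $e^{\langle\mu,U\rangle}$ is extended $X$-harmonic in $\mathbb R^d$.*

*Proof.* It suffices to check the mean value property in the balls $B_R$. Let $f$ be the constant value of $U$ on $\partial B_R$. Then $U=f+4\mathcal G(U^2)$ throughout $B_R$; when $U=W$, both sides are infinite at $0$. So $W_f\le U$. Away from $0$, the difference $z=U-W_f$ satisfies
$$0\le z\le\mathcal G(8Wz).$$
The function $\psi=|x|^{-(d-2)/2}$ satisfies $-\Delta\psi=\frac{(d-2)^2}4|x|^{-2}\psi$. Hence
$$\mathcal G(8W\psi)\le\chi\,\psi,\qquad\chi=\frac{16(d-4)}{(d-2)^2}.$$
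For $d\ge16$ we have $\chi<1$, because $(d-2)^2-16(d-4)=(d-10)^2-32>0$.

Since $z\le W\le C_R\psi$ in $B_R$, iteration gives $z\le C_R\chi^j\psi\to0$. Thus $W_f=U$ away from $0$, and the integral equations give equality at $0$ as well. Now apply (25). ∎

After a translation, assume $0\in D$. Fix $x\in D\setminus\{0\}$.

**Failure of (ii).** The extended $X$-harmonic function
$$H(\mu)=\exp\Big(\frac{d-4}2\int\frac{\mu(dy)}{|y|^2}\Big)$$
is finite at $\delta_x$ and infinite at $\delta_0$.

**Failure of (iii).** Take $O=D$ and $f=W|_{\partial D}$. By Lemma 6 and (25), $W_f=W$ in $D$. If (iii) held, then $v_n(0)\le Cv_n(x)$ for all $n$. Summing over $n$ would give $\infty=W(0)\le CW(x)$, which is false.

**Failure of (i) and (iv).** In $B_1$, take the constant boundary value $f=c/(1+\varepsilon)$. The function $c/(|y|^2+\varepsilon)$ is a bounded supersolution, since
$$-\Delta(|y|^2+\varepsilon)^{-1}\ge(2d-8)(|y|^2+\varepsilon)^{-2}.$$
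So $W_f$ is bounded, smooth and at most $W$. It is radial and superharmonic, so its maximum is at $0$. By monotone convergence and the proof of Lemma 6, $W_f(0)\to\infty$ as $\varepsilon\downarrow0$.

Put $r=W_f(0)^{-1/2}$. The functions $r^2W_f(r\,\cdot)$ solve $-\Delta U=4U^2$ in $B_{1/r}$, equal $1$ at the origin, and are bounded by $\min(1,W)$. By elliptic estimates, a subsequence converges to a smooth radial entire solution $U$ with $0\le U\le W$ and $U(0)=1$.

By Lemma 6, for each $L>0$ the function
$$H_L(\mu)=\exp\langle\mu,L^2U(L\,\cdot)\rangle$$
is $X$-harmonic in $\mathbb R^d$. It is not of the form $a+b|\mu|$, so (iv) fails. Moreover,
$$H_L(\delta_0)=e^{L^2},\qquad H_L(\delta_x)\le e^{W(x)}.$$
So (i) fails even for finite functions. This completes the proof of Theorem A. ∎

Taking $x_0=x$, the functions $H_L/H_L(\delta_{x_0})$ also show that $\mathcal H(D)$ is never compact when $d\ge16$. The dimension restriction in Theorem B(b) is therefore sharp.

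## References

[BSS] S. Burgdorf, C. Scheiderer, M. Schweighofer, Pure states, nonnegative polynomials and sums of squares, *Comment. Math. Helv.* 87 (2012).

[BV] H. Brezis, J. L. Vázquez, Blow-up solutions of some nonlinear elliptic problems, *Rev. Mat. Univ. Complut. Madrid* 10 (1997).

[CR] M. G. Crandall, P. H. Rabinowitz, Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems, *Arch. Rational Mech. Anal.* 58 (1975).

[D1] E. B. Dynkin, *Diffusions, Superdiffusions and Partial Differential Equations*, AMS, 2002.

[D2] E. B. Dynkin, *Superdiffusions and Positive Solutions of Nonlinear Partial Differential Equations*, AMS, 2004.

[D3] E. B. Dynkin, Harmonic functions and exit boundary of superdiffusion, *J. Funct. Anal.* 206 (2004).

[D4] E. B. Dynkin, On extreme $X$-harmonic functions, *Math. Res. Lett.* 13 (2006).

[F] A. Farina, On the classification of solutions of the Lane–Emden equation on unbounded domains of $\mathbb R^N$, *J. Math. Pures Appl.* 87 (2007).

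[HL] Q. Han, F. Lin, *Elliptic Partial Differential Equations*, 2nd ed., Courant Lecture Notes 1, AMS, 2011.

[JL] D. D. Joseph, T. S. Lundgren, Quasilinear Dirichlet problems driven by positive sources, *Arch. Rational Mech. Anal.* 49 (1973).

[S] A. D. Sezer, Exit densities of super-Brownian motion as extreme $X$-harmonic functions, arXiv:1305.1351.

[SS1] T. S. Salisbury, A. D. Sezer, Conditioning super-Brownian motion on its boundary statistics, and fragmentation, *Ann. Probab.* 41 (2013); arXiv:1205.2137.

[SS2] T. S. Salisbury, A. D. Sezer, Moment densities of super-Brownian motion, and a Harnack estimate for a class of $X$-harmonic functions, arXiv:1206.6789.
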